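# Tilted Dobrushin states, a continuum of Ising phases, and localization of Lipschitz surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Gibbs states with a localized tilted interface for the nearest-neighbour Ising model on $\mathbb Z^d$, $d\ge4$. In particular, the interface orthogonal to $(1,\dots,1)$ is localized at every temperature below the critical one. We deduce that there are continuum many extremal Gibbs states, for all $\beta>\beta_c$ if $d\ge5$ and for $\beta>\frac12\log3$ if $d=4$. This disproves, for $d\geq 4$, the conjecture that there are only countably many. The same method proves zero-slope localization in every dimension $d\ge3$ for graph homomorphisms and for all isotropic convex gradient models, including the hammock potential.

## 1. Results

### 1.1 The Ising model

Consider the zero-field nearest-neighbour ferromagnet on $\mathbb Z^d$ at inverse temperature $\beta$. Let $\mu^\pm$ be the plus and minus states, and put $m^*=\mu^+(\sigma_0)$.

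**Previous results.** Dobrushin [Do] proved that an interface orthogonal to a coordinate axis is localized for $d\ge3$ and large $\beta$. Van Beijeren [vB] obtained non-translation-invariant states for $\beta>\beta_c(d-1)$, and Jiang and Lang [JL] recently reached all $\beta>\beta_c(d)$ for $d\ge4$. The last two proofs reflect the lattice in the interface itself. Even with the diagonal reflections of [MM], this is possible only for the normals $e_i$ and $e_i\pm e_j$.

I know of no localization result for the Ising model with any other normal. For $d=3$, Laslier and Lubetzky [LL] proved that low-temperature interfaces tilted in both directions are rough. For height functions, Adhikari, Gheissari and Peled [AGP] proved localization at low temperature when the slope has two zero coordinates.

The set of extremal Ising states on $\mathbb Z^d$, $d\ge3$, has been conjectured to be at most countable. See the introduction of [Ve] for a recent statement.

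**New results.** Fix $n\in\mathbb R^d$ with $\max_i|n_i|=1$. Consider the Ising measure in
$$\{x\in\mathbb Z^d:|n\cdot x|\le M\}\cap[-L,L]^d$$
with boundary spins $+1$ where $n\cdot x\ge0$ and $-1$ elsewhere. An *$n$-Dobrushin state* is any limit obtained by letting $L\to\infty$ and then $M\to\infty$ along subsequences. Such limits exist by compactness and are Gibbs states.

**Theorem 1.** *Let $d\ge4$, and assume one of the following.*

* **(A)** *$\beta>\beta_c(d)$, and $n$ has either four coordinates of equal absolute value or three zero coordinates.*
* **(B)** *$\beta>\frac12\log3$, and $n$ has two zero coordinates.*

*Then every $n$-Dobrushin state $\mu$ satisfies*
$$\mu(\sigma_x)\to\pm m^*\qquad\text{as }n\cdot x\to\pm\infty .$$

The remaining coordinates of $n$ are arbitrary and may be irrational.

**Corollary 2.** *Suppose that $d\ge5$ and $\beta>\beta_c(d)$, or that $d=4$ and $\beta>\frac12\log3$. Then the Ising model on $\mathbb Z^d$ has continuum many extremal Gibbs states, even modulo lattice symmetries and spin flip.*

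### 1.2 Height functions

Let $\mathbb A$ be $\mathbb Z$ or $\mathbb R$, with counting or Lebesgue measure. Let $U:\mathbb A\to[0,\infty]$ be even and convex, with $U(0)=0$ and $U(t)\to\infty$ as $t\to\infty$. Assume $U(\delta)<\infty$ for some positive $\delta\in\mathbb A$. The gradient model has formal Hamiltonian $\sum_{u\sim v}U(\varphi_u-\varphi_v)$.

**Previous results.** Localization for $d\ge3$ is a question going back to Brascamp, Lieb and Lebowitz [BLL]. For integer heights it is the zero-slope case of a conjecture of Sheffield [Sh, §10.2.2].

For real heights it is known under additional convexity or monotonicity assumptions [BLL, MP, Se]. These exclude the hammock potential, which is $0$ on $[-1,1]$ and $\infty$ elsewhere. For integer heights it is known at low temperature and for special potentials, such as the Gaussian and solid-on-solid ones (see [AGP]). For uniform integer Lipschitz functions and graph homomorphisms it was known only in high dimensions, as was phase coexistence for 3-colourings [Pe, GKRS].

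**New results.**

**Theorem 3.** *For every $d\ge3$ and every $U$ as above, there is a translation-invariant ergodic Gibbs measure on $\mathbb A^{\mathbb Z^d}$ with $\mathbb E\varphi_0^2<\infty$.*

This is a Gibbs measure for the heights themselves, so slope zero is localized in the sense defined in [AGP].

A *homomorphism* is an integer function with $|\varphi_u-\varphi_v|=1$ for $u\sim v$. We take it to be even on even sites.

**Theorem 4.** *Let $d\ge3$.*

1. *Let $\Lambda\subset\mathbb Z^d$ be finite, with outer boundary $\partial\Lambda$ consisting of even sites. A uniform homomorphism on $\Lambda\cup\partial\Lambda$ vanishing on $\partial\Lambda$ satisfies $\mathbb E\varphi_x^2\le C$ for all $x$, where $C$ is an absolute constant.*
2. *Proper 3-colourings of $\mathbb Z^d$ have at least three Gibbs measures that are invariant under even translations and have maximal entropy.*

### 1.3 Method and scope

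Our study of tilted interfaces is motivated by the treatment of the 111 interface of the Falicov–Kimball model by Datta, Messager and Nachtergaele [DMN]. They view a degenerate tilted interface as a system in its own plane, whose phases are translates of one another. They then use lattice translations, in place of spin flip, in a Peierls argument.

Our proofs rest on two inequalities. Both use only symmetries that preserve the interface.

* Lemma 6 is a Peierls bound in which a contour is erased against its own translates.
* Lemma 5 is an infrared bound that needs only three diagonal mirrors. Unlike the bound of [FSS], it needs no quadratic interaction, and no edges within the plane of the interface.

Lemma 5 builds on the classical spectral representation. Aizenman and Duminil-Copin [AD] used that representation in several directions for their sliding-scale infrared bound. Combining an infrared bound with Bodineau's theorem is an idea of [JL]. The ordering of translates in Section 5 is the Birkhoff property of plane-like minimizers [CL].

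Three limitations should be noted. Theorem 1 does not cover generic normals, and it uses the stated order of limits, whereas [JL] treats cubes. The countability conjecture remains open for $d=3$. For general $U$ we do not prove a finite-volume bound like Theorem 4(1).

## 2. Standard tools

**Bodineau's theorem** [Bo]. For $d\geq3$ and $\beta>\beta_c$, every translation-invariant Ising Gibbs state equals $\lambda\mu^++(1-\lambda)\mu^-$ for some $\lambda\in[0,1]$.

**The sorting inequality** [RS, AK]. Let $E\subset\mathbb R$ and $\Lambda$ be finite. Given $\omega^1,\dots,\omega^N\in E^\Lambda$, sort their values at each site to obtain $\omega^{(1)}\ge\dots\ge\omega^{(N)}$. If nonnegative functions $f_i,g_i$ satisfy $\prod_i f_i(\omega^i)\le\prod_i g_i(\omega^{(i)})$ for all $N$-tuples, then
$$\prod_i\sum_\omega f_i(\omega)\le\prod_i\sum_\omega g_i(\omega).$$
The case $N=2$ is the four functions theorem. That case also holds for Lebesgue integrals [KR], and it implies the FKG and Holley inequalities.

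**Maximal states.** We use nearest-neighbour models with bounded spins, some of which may be frozen. Their weights satisfy $w(\omega)w(\omega')\le w(\omega\vee\omega')w(\omega\wedge\omega')$. Write $(\theta_y\omega)_x=\omega_{x+y}$. For a finite set $\Lambda$ of unfrozen sites, let $\nu_\Lambda$ be the measure with maximal boundary condition.

**(M1)** The measures $\nu_\Lambda$ decrease stochastically as $\Lambda$ grows. Their limit $\nu$, the *maximal state*, does not depend on the exhaustion. It is therefore invariant under every lattice symmetry of the model. The *minimal state* is defined in the same way.

**(M2)** $\operatorname{Cov}_\nu(f,g\circ\theta_y)\to0$ as $y\to\infty$ through translations preserving the model. Here $f$ and $g$ are differences of increasing continuous local functions.

To see this, take $f,g\ge0$ increasing. For large $y$,
$$\nu(f\cdot g\circ\theta_y)\le\nu_{\Lambda\cup(\Lambda+y)}(f\cdot g\circ\theta_y)=\nu_\Lambda(f)\nu_\Lambda(g).$$
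Now let $\Lambda$ grow. FKG gives the matching lower bound.

**(M3)** Let $\alpha=\pm e_i\pm e_j$ with $i\ne j$, and suppose the reflection $r_\alpha x=x-(\alpha\cdot x)\alpha$ preserves the model. Then
$$\nu\big(\overline{F\circ r_\alpha}\;F\big)\ge0$$
for every continuous local function $F$ of the spins in $\{\alpha\cdot x\ge0\}$.

Indeed, no edge joins $\{\alpha\cdot x>0\}$ to $\{\alpha\cdot x<0\}$. In a symmetric volume, given the spins on the mirror, the two sides are independent and have mirror-image laws. This proves the inequality for symmetric $\Lambda$, and by (M1) it passes to $\nu$. Thus one and the same state is reflection positive in all these mirrors.

## 3. An infrared bound from three mirrors

Let $\alpha_1,\alpha_2,\alpha_3$ be vectors with
$$|\alpha_i|^2=2,\qquad\alpha_1\cdot\alpha_2=\alpha_2\cdot\alpha_3=-1,\qquad\alpha_1\cdot\alpha_3=0.$$
We will use the two triples
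$$(e_1-e_2,\ e_2-e_3,\ e_3-e_4)\qquad\text{and}\qquad(e_2-e_3,\ e_1-e_2,\ e_2+e_3).\tag{1}$$
Let $\Gamma$ be the lattice generated by the $\alpha_i$, and put $B_R=\{\sum_i k_i\alpha_i:k_i\in\mathbb Z,\ 0\le k_i<R\}$.

**Lemma 5.** *Let $(X_y)_{y\in\Gamma}$ be a real stationary square-integrable field whose covariance $G(y)$ tends to $0$ at infinity. For each $\alpha\in\{\alpha_1,\alpha_2,\alpha_3\}$, suppose that $G\circ r_\alpha=G$ and*
$$\sum_{y,y'}\overline{f(y)}f(y')\,G(y'-r_\alpha y)\ge0\tag{2}$$
*for all finitely supported $f$ on $\{y\in\Gamma:\alpha\cdot y\ge0\}$. Put $D=\max_i\mathbb E(X_{\alpha_i}-X_0)^2$. Then*
$$\operatorname{Var}\Big(R^{-3}\sum_{y\in B_R}X_y\Big)\le\varepsilon_RD\qquad(R=1,2,\dots),$$
*where the $\varepsilon_R$ are finite absolute constants tending to $0$. In particular, $\operatorname{Var}X_0\le\varepsilon_1D$.*

*Proof.* Let $V$ be the real span of $\Gamma$. Let $\mathbb T=V/\{p:p\cdot\Gamma\subset2\pi\mathbb Z\}$, with Haar probability measure $dp$. The coordinates $p\cdot\alpha_i$ identify $\mathbb T$ with $(\mathbb R/2\pi\mathbb Z)^3$.

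Write $G(y)=\int e^{ip\cdot y}S(dp)$ with $S\ge0$. Since $G\to0$, we have $S(\{0\})=0$. Put $s_\alpha(p)=\sin^2(\alpha\cdot p/2)$.

**Step 1: one mirror.** We claim that for each of the three vectors $\alpha$, each $t\in\mathbb R$ and each continuous $F\ge0$ on $\mathbb T$,
$$\int F(p)s_\alpha(p)\,S(dp)\le4\int F(p+t\alpha)\,S(dp).\tag{3}$$

Let $y^\perp$ be the component of $y$ orthogonal to $\alpha$. By the Schur product theorem, multiplying $G(y)$ by $e^{-\epsilon|\alpha\cdot y|-\epsilon|y^\perp|^2}$ preserves positive definiteness and the hypotheses for this $\alpha$. The corresponding spectral measures converge weakly to $S$ as $\epsilon\to0$. So in proving (3) we may assume that $G$ is summable. Then $S=\widehat G\,dp$, where $\widehat G(p)=\sum_yG(y)e^{-ip\cdot y}$.

Fix $q\in V$ orthogonal to $\alpha$. For $k\in\mathbb Z$, set
$$g(k)=\sum_{y:\ \alpha\cdot y=k}G(y)e^{-iq\cdot y}.$$
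The symmetries $G\circ r_\alpha=G$ and $G(-y)=G(y)$ show that $g$ is even and real.

The sets $\{\alpha\cdot y=k\}$ are cosets of one rank-two lattice. Given a finite sequence $(c_k)_{k\ge0}$, apply (2) to
$$f(y)=c_{\alpha\cdot y}\,e^{-iq\cdot y}\,\mathbf 1\{|y^\perp|\le\ell\}.$$
Divide by $\ell^2$ and let $\ell\to\infty$. This gives $\sum_{j,k\ge0}\bar c_jc_k\,g(j+k)\ge0$.

By Hamburger's moment theorem, $g(k)=\int a^{|k|}\rho(da)$ for a positive measure $\rho$ on $\mathbb R$. Since $g(2k)\to0$, this measure is carried by $(-1,1)$. Summing the series gives
$$\widehat G(q+\tau\alpha)=\int\frac{1-a^2}{1-2a\cos\tau+a^2}\,\rho(da).$$
The denominator lies between $\sin^2\tau$ and $4$. Hence, for all $\tau$ and $\tau'$,
$$\sin^2\tau\;\widehat G(q+\tau\alpha)\le\int(1-a^2)\,\rho(da)\le4\,\widehat G(q+\tau'\alpha).$$
For $p=q+\tau\alpha$ we have $s_\alpha(p)=\sin^2\tau$. Thus $s_\alpha(p)\widehat G(p)\le4\widehat G(p-t\alpha)$, which proves (3).

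**Step 2: two mirrors.** Define
$$S_i(F)=\int Fs_{\alpha_i}\,dS,\qquad A_iF(p)=\frac1{2\pi}\int_0^{2\pi}F(p+t\alpha_i)\,dt.$$
Let $|i-j|=1$. Apply (3) with $\alpha=\alpha_i$ to the function $F(p)s_{\alpha_j}(p-t\alpha_i)$, and average over $t\in[0,2\pi]$. Since $\alpha_i\cdot\alpha_j=-1$, the average of $s_{\alpha_j}(p-t\alpha_i)$ is $1/2$ for every $p$. Therefore
$$S_i(F)\le8\,S_j(A_iF).\tag{4}$$

**Step 3: three mirrors.** The operator $A_i$ multiplies the character $e^{ip\cdot y}$ by $\mathbf 1\{\alpha_i\cdot y=0\}$. So any product containing all three $A_i$ sends $F$ to the constant $\int F\,dp$.

Apply (4) four times, along one of the index sequences
$$(1,2,3,2,1),\qquad(2,1,2,3,2),\qquad(3,2,1,2,3).$$
Since $S_i(1)=\frac14\mathbb E(X_{\alpha_i}-X_0)^2\le D/4$, we obtain $S_i(F)\le1024\,D\int F\,dp$ for each $i$.

The function $W=\sum_is_{\alpha_i}$ vanishes only at $0$, where $S$ has no atom. Hence
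$$S(dp)\le3072\,D\,\frac{dp}{W(p)}.$$
The zero of $W$ is quadratic, so $1/W$ is integrable on the three-dimensional torus. The lemma follows with
$$\varepsilon_R=3072\int\Big|R^{-3}\sum_{y\in B_R}e^{ip\cdot y}\Big|^2\frac{dp}{W(p)},$$
which tends to $0$ by dominated convergence. ∎

## 4. A Peierls bound from translations

Let $\Pi=\mathbb Z^2\times\{0\}^{d-2}$. For a finite set $\gamma$ of oriented edges of $\Pi$, put
$$E_\gamma=\{\sigma_u=+1\text{ and }\sigma_v=-1\text{ for all }(u,v)\in\gamma\}.$$

**Lemma 6.** *Let $\kappa$ be a limit of finite-volume Ising measures with arbitrary deterministic boundary conditions, in volumes that eventually contain each site of $\Pi$. Suppose the law of $\sigma|_\Pi$ under $\kappa$ is invariant under translations of $\Pi$ and under $x\mapsto-x$. Then $\kappa(E_\gamma)\le e^{-2\beta|\gamma|}$.*

*Proof.* Given $\gamma_1,\dots,\gamma_N$, let $k(u,v)$ be the number of $i$ with $(u,v)\in\gamma_i$. We claim that
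$$\prod_i\kappa(E_{\gamma_i})\le K:=\exp\Big(-4\beta\sum_{\{u,v\}}\min\{k(u,v),k(v,u)\}\Big).\tag{5}$$
It suffices to prove this in finite volume. There the weight of a configuration is $w(\sigma)=\exp(-2\beta\cdot\#\{\text{disagreeing edges}\})$.

Take $N$ configurations. On a given edge, suppose $N_1$ of them read $(+,-)$ and $N_2$ read $(-,+)$. After sorting, exactly $|N_1-N_2|$ disagree on this edge. So sorting removes $2\min(N_1,N_2)$ disagreements, and it preserves the boundary condition.

Consequently, if $\sigma^i\in E_{\gamma_i}$ for all $i$, then $\prod_iw(\sigma^i)\le K\prod_iw(\sigma^{(i)})$. The sorting inequality with $f_i=w\mathbf 1_{E_{\gamma_i}}$ and $g_i=K^{1/N}w$ gives (5).

Now put $-\gamma=\{(-u,-v):(u,v)\in\gamma\}$. Apply (5) to the $2\ell^2$ sets $\gamma+y$ and $-\gamma+y$, with $y\in\{1,\dots,\ell\}^2$. Each of the corresponding events has probability $\kappa(E_\gamma)$.

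Let $b_j$ be the number of edges of $\gamma$ parallel to $e_j$. The map $\gamma\mapsto-\gamma$ reverses directions. Hence $k(u,v)=k(v,u)=b_j$ for at least $\ell^2-O_\gamma(\ell)$ edges parallel to $e_j$. Therefore
$$\kappa(E_\gamma)^{2\ell^2}\le\exp\big(-4\beta|\gamma|(\ell^2-O_\gamma(\ell))\big).$$
Take the $2\ell^2$-th root and let $\ell\to\infty$. ∎

## 5. Proofs of Theorem 1 and Corollary 2

### 5.1 Slab states

Freeze the spins to $+1$ where $n\cdot x>b$ and to $-1$ where $n\cdot x<a$. Let $\nu_{a,b}$ be the maximal state in the remaining slab. The maximal and minimal states both decrease stochastically when $a$ or $b$ increases.

Write $\nu_M=\nu_{-M,M}$ and $m_M(x)=\nu_M(\sigma_x)$. Since $\theta_v\nu_M=\nu_{-M-n\cdot v,\,M-n\cdot v}$,
$$\theta_v\nu_M\text{ is stochastically nondecreasing as a function of }n\cdot v.\tag{6}$$
The map $\sigma_x\mapsto-\sigma_{-x}$ exchanges the maximal and minimal states of the slab $|n\cdot x|\le M$. So the minimal state has magnetization $-m_M(-x)$, and in particular $m_M(0)\ge0$.

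Let $\rho_M$ be any limit, as $L\to\infty$, of the measures defining Dobrushin states. It lies between the minimal and maximal states, so
$$-m_M(-x)\le\rho_M(\sigma_x)\le m_M(x).\tag{7}$$

We first show that the interface stays centred even in the maximal state.

**Lemma 7.** *If $M\ge2$ and $n\cdot x\le-2$, then $m_M(x)\le0$.*

*Proof.* Constants in this proof may depend on $M$. Choose a unit lattice vector $e$ with $n\cdot e=1$. Each lattice line parallel to $e$ meets the top layer $T=\{M-1<n\cdot x\le M\}$ exactly once.

Add a field $h\in[0,1]$ on $T$. Let $m_h^\pm$ be the magnetizations of the resulting maximal and minimal states, and put $\Delta_h=m_h^+-m_h^-\ge0$.

Intersect the slab with the $L^{d-1}$ lines parallel to $e$ that are indexed by a cube of side $L$. Let $Z^\pm(h)$ be the partition functions of this volume, with spins $\pm1$ in the rest of the slab. Only $O(L^{d-2})$ edges join the volume to the rest of the slab. Hence $|\log(Z^+/Z^-)|=O(L^{d-2})$, uniformly in $h$.

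By the mean value theorem, the derivative of $\log(Z^+/Z^-)$ is $O(L^{d-2})$ at some $h\in[0,1]$. By (M1), this derivative is at least the sum of $\Delta_h$ over the $L^{d-1}$ top sites. So on one of the lines, $\Delta_h=O(1/L)$ at the top site.

Couple the two states monotonically. The single-site Gibbs equation reads $\mathbb E\sigma_u=\mathbb E\tanh(\beta\sum_{v\sim u}\sigma_v+h\mathbf 1_T(u))$. For $u$ in the slab it gives
$$\Delta_h(u)\ge\frac{\beta}{\cosh^2(2d\beta+1)}\,\Delta_h(u-e).$$
Thus $\Delta_h=O(1/L)$ along the whole of the chosen line. Let $z$ be its site with $-2<n\cdot z\le-1$.

Freezing $T$ to $+1$ and lowering the bottom wall by one both increase the minimal state. The result is the minimal state of the slab $-M-1\le n\cdot x\le M-1$, which is a translate of the original slab by $-e$. Since $n\cdot(-z-e)\ge0$, we get
$$m_h^-(z)\le-m_M(-z-e)\le-m_M(0)\le0.$$
For $n\cdot x\le-2$, (6) now gives $m_M(x)\le m_M(z)\le m_h^+(z)\le O(1/L)$. Let $L\to\infty$. ∎

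### 5.2 Slab states cannot converge to a mixture

**Lemma 8.** *Assume (A) or (B). If $\lambda\mu^++(1-\lambda)\mu^-$ lies in the weak closure of the family $\{\theta_v\nu_M:v\in\mathbb Z^d,\ M\ge2\}$, then $\lambda\in\{0,1\}$.*

*Proof.* Let $\kappa$ be a member of the family. We may assume that its slab contains the origin, since $\sigma_0$ is not deterministic in the limit.

**Case (A).** After a lattice symmetry, either $n_1=n_2=n_3=n_4$ or $n_1=n_2=n_3=0$. The corresponding triple in (1) is orthogonal to $n$. So $\Gamma$ and the three reflections preserve $n\cdot x$, and hence preserve the slab model.

By (M1)–(M3), Lemma 5 applies to $X_y=\sigma_y$, with $D\le4$. It gives
$$\operatorname{Var}_\kappa\Big(R^{-3}\sum_{y\in B_R}\sigma_y\Big)\le4\varepsilon_R.$$
This bound passes to weak limits. In the mixture, the same variance is at least $4\lambda(1-\lambda)(m^*)^2$. Since $m^*>0$, letting $R\to\infty$ gives $\lambda(1-\lambda)=0$.

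**Case (B).** We may assume $n_1=n_2=0$. By (M1), $\kappa$ is invariant under translations of $\Pi$ and under reversing the first two coordinates. So Lemma 6 applies.

Draw the dual edges that cross disagreeing edges of $\Pi$. Split each dual vertex of degree four into two corners, by a fixed rule independent of the spins. This produces edge-disjoint contours, each with plus spins consistently on one side.

At most $3^k$ oriented trails of length $k$ start with a given dual edge. By Lemma 6, each occurs with plus spins on its left with probability at most $e^{-2\beta k}$. Since $3e^{-2\beta}<1$, all contours are almost surely finite. Moreover, a given site is surrounded by a contour of length at least $R$ with probability at most
$$\delta_R=\sum_{k\ge R}k\,(3e^{-2\beta})^k,$$
which tends to $0$ as $R\to\infty$.

Let $N_u$ count the contours of length less than $R$ that surround $u$, and put $\chi_u=(-1)^{N_u}\sigma_u$. This is a local function, and it is odd under spin flip.

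The product $\sigma_u\sigma_v$ is $-1$ exactly when an odd number of contours separate $u$ from $v$. Hence $\chi_u=\chi_v$ unless a contour of length at least $R$ surrounds $u$ or $v$. Thus $\kappa(\chi_0\chi_v)\ge1-4\delta_R$ for all $v\in\Pi$. By (M2),
$$\kappa(\chi_0)^2\ge1-4\delta_R.\tag{8}$$
This also passes to weak limits. In the mixture, $\chi_0$ has mean $(2\lambda-1)\mu^+(\chi_0)$. So $(2\lambda-1)^2\ge1-4\delta_R$ for every $R$, and $\lambda\in\{0,1\}$. ∎

### 5.3 Proof of Theorem 1

In both cases $\beta>\beta_c(d)$, because $\frac12\log3>\beta_c(2)\ge\beta_c(d)$.

Let $\mu=\lim_k\rho_{M_k}$. Passing to a subsequence, we may assume that $\nu_{M_k}$ converges to a Gibbs state $\nu$ on $\mathbb Z^d$. Put $m(x)=\nu(\sigma_x)$.

By (6), $\theta_v\nu$ is monotone in $n\cdot v$. It therefore converges as $n\cdot v\to-\infty$, and the limit is a translation-invariant Gibbs state. By Bodineau's theorem and Lemma 8, this limit is $\mu^+$ or $\mu^-$. Lemma 7 excludes $\mu^+$. Hence $m(x)\to-m^*$ as $n\cdot x\to-\infty$.

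By (7), $-m(-x)\le\mu(\sigma_x)\le m(x)$. Every Gibbs state satisfies $|\mu(\sigma_x)|\le m^*$. Both asserted limits follow. ∎

**Remark.** In case (B), take $R=4$ in (8), so that $\chi=\sigma$. For large $\beta$, this shows that $|m(x)|$ is close to $1$ at every site. By (6), the sites with $m(x)>0$ then form a lattice half-space. So, among the many staircases of minimal energy, $\nu$ follows an evenly spaced one. This parallels the ground state selection of [DMN] and the structure found for height functions in [AGP].

### 5.4 Proof of Corollary 2

For $t\in[0,1]$, let $\mu_t$ be a Dobrushin state with normal $n_t=(0,\dots,0,t,1)$. Theorem 1 applies, through (A) if $d\ge5$ and through (B) if $d=4$. Let $\mu_t=\int\kappa\,\pi_t(d\kappa)$ be the extremal decomposition [Ge, Ch. 7].

For $t\ne t'$, choose $v\in\mathbb Z^d$ with $n_t\cdot v>0>n_{t'}\cdot v$. Every Gibbs state has $|\kappa(\sigma_x)|\le m^*$. So by Theorem 1, as $k\to\infty$, the quantity $\kappa(\sigma_{kv})$ tends to $m^*$ in $\pi_t$-probability and to $-m^*$ in $\pi_{t'}$-probability. Hence $\pi_t$ and $\pi_{t'}$ are mutually singular.

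A countable set cannot carry uncountably many mutually singular probability measures. So the set of extremal states is uncountable. It is a $G_\delta$ subset of a compact metrizable space, and therefore has the cardinality of the continuum. The symmetry group is countable, so the same holds for the set of orbits. ∎

## 6. Proofs of Theorems 3 and 4

We treat gradient models and homomorphisms together. For homomorphisms, "symmetry" means a parity-preserving symmetry.

For a positive even integer $M$, confine the heights with the single-site factor
$$e^{-\varphi_x^2/M^2}\,\mathbf 1\{|\varphi_x|\le M\}.\tag{9}$$
The lattice condition of Section 2 holds, by convexity of $U$, or because homomorphisms are closed under $\vee$ and $\wedge$. The maximal configuration is $\varphi\equiv M$. For homomorphisms it is $M$ on even sites and $M-1$ on odd sites. In this section, $\nu_M$ denotes the maximal state of this confined model.

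### 6.1 A uniform second moment

**Lemma 9.** *$\sup_{M,x}\nu_M(\varphi_x^2)<\infty$. For homomorphisms the bound is an absolute constant.*

*Proof.* **Gradients.** For homomorphisms, $(\varphi_u-\varphi_v)^2=1$ on every edge. For a gradient model, fix an edge $uv$ and put
$$I_j=[j\delta,(j+1)\delta),\qquad P(j,k)=\nu_M(\varphi_u\in I_j,\ \varphi_v\in I_k).$$

Let $j>k$. Take two configurations whose values at $(u,v)$ lie in $I_j\times I_k$ and $I_k\times I_j$. Their maximum and minimum have values in $I_j\times I_j$ and $I_k\times I_k$. The total energy on $uv$ is at least $2U((j-k-1)\delta)$ before sorting and at most $2U(\delta)$ afterwards. On every other edge it does not increase. The four functions theorem gives
$$P(j,k)P(k,j)\le e^{2U(\delta)-2U((j-k-1)\delta)}P(j,j)P(k,k).$$
This holds first in finite volume. It passes to $\nu_M$ because the finite-volume fields can be coupled to decrease, and $\mathbf 1_{I_j}$ is right-continuous.

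A lattice symmetry exchanges $u$ and $v$, so $P(j,k)=P(k,j)$. By Cauchy–Schwarz,
$$\sum_kP(k+r,k)\le e^{U(\delta)-U((r-1)\delta)}\qquad(r\ge1).$$
Since $U$ grows at least linearly, $\nu_M((\varphi_u-\varphi_v)^2)$ is bounded uniformly in $M$.

**Variance.** By (M1)–(M3), Lemma 5 applies to $X_y=\varphi_y$ with the second triple in (1). Each $\alpha_i$ is a sum of two lattice steps, so $D$ is bounded uniformly in $M$. Hence so is $\operatorname{Var}_{\nu_M}\varphi_0$. For homomorphisms, $D\le4$.

**Mean.** Multiply (9) by $e^{h\varphi_x}$. Let $m^\pm(h)$ be the mean heights in the maximal and minimal states, averaged over the two sublattices. Let $Z^\pm(h)$ be the corresponding partition functions in a cube $Q$ of even side $L$. We claim that, for fixed $M$ and $h$,
$$Z^+(h)\le e^{O(L^{d-1})}Z^-(h).\tag{10}$$

Consider the shell of fixed width $K$ just inside the boundary of $Q$. Let $Y(\xi,\zeta)$ be its partition function with outer boundary values $\xi$ and inner boundary values $\zeta$. The four functions theorem gives
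$$Y(+,\zeta)\,Y(-,+)\le Y(+,+)\,Y(-,\zeta).$$
Clearly $Y(+,+)\le e^{O(L^{d-1})}$.

If $K$ is large enough, a finite-energy ramp from the minimal to the maximal configuration fits in the shell. This gives $Y(-,+)\ge e^{-O(L^{d-1})}$. For real heights, integrate over the configurations within $\delta/4$ of a ramp of slope at most $\delta/2$. Thus $Y(+,\zeta)\le e^{O(L^{d-1})}Y(-,\zeta)$. Integrating over the heights enclosed by the shell proves (10).

For $h>0$, convexity of $\log Z^\pm$ and (M1) give
$$\log\frac{Z^+(h)}{Z^+(0)}\ge h\,m^+(0)L^d,\qquad\log\frac{Z^-(h)}{Z^-(0)}\le h\,m^-(h)L^d.$$
By symmetry $Z^+(0)=Z^-(0)$. With (10), letting $L\to\infty$ yields $m^+(0)\le m^-(h)$.

Take $h=4/M^2$, so that the Gaussian factor is centred at $2$. Raising the walls to $[-M+2,M+2]$ increases the minimal state. It turns that state into the minimal state for $h=0$, shifted up by $2$. Therefore
$$m^+(0)\le m^-(h)\le m^-(0)+2=2-m^+(0).$$
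Also $m^+(0)\ge m^-(0)=-m^+(0)$. So $0\le m^+(0)\le1$.

Together with the variance bound, this proves the lemma for gradient models. For homomorphisms, use in addition that neighbouring heights differ by $1$. ∎

### 6.2 Proof of Theorem 3

By Lemma 9, a subsequence of $(\nu_M)$ converges weakly to an invariant measure $\nu$ with finite second moments. The factor (9) tends to $1$ uniformly on compact sets. For integer heights, including homomorphisms, the Gibbs equations therefore pass to the limit.

For real heights, hard constraints need a little care. Fix a finite set $\Lambda$. For $\psi$ equal to $\varphi$ off $\Lambda$, let $w_\Lambda(\psi)$ be the product of $e^{-U(\psi_u-\psi_v)}$ over the edges meeting $\Lambda$. We claim that the measure
$$\nu(d\varphi)\,w_\Lambda(\psi)\,d\psi_\Lambda$$
is symmetric under exchanging $\varphi_\Lambda$ and $\psi_\Lambda$.

In finite volume this holds with the factors (9) included in $w_\Lambda$. Test it against a continuous, compactly supported function of finitely many coordinates. The $\psi_\Lambda$-integral is bounded and continuous in $\varphi$, because $e^{-U}$ has at most two discontinuities. So the symmetry survives both the infinite-volume limit and the limit $M\to\infty$.

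This symmetry is the Gibbs equation in $\Lambda$, provided $\int w_\Lambda\,d\psi_\Lambda>0$ almost surely. For that, it suffices that every gradient lie almost surely in the interior of $\{U<\infty\}$.

The law of a gradient under $\nu$ is symmetric and is supported in the closure of that interval. It is log-concave, by Prékopa's theorem and because log-concavity is preserved under weak limits. So it is either the point mass at $0$ or has a density. In both cases it gives no mass to the endpoints.

Thus $\nu$ is a Gibbs measure. Almost every ergodic component of $\nu$ is Gibbs [Ge, Ch. 14] and has a finite second moment. ∎

### 6.3 Proof of Theorem 4

**Part 1.** We use the FKG property of $|\varphi|$, an idea from [BHM]. Consider the confined model in a large cube $Q$ with maximal boundary condition. Then $f=|\varphi|$ is a nonnegative homomorphism, with weight
$$2^{k(f)}\prod_{x\in Q}e^{-f_x^2/M^2}.$$
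Here $k(f)$ is the number of components of $\{f>0\}$ not connected to $Q^c$.

Only even sites can be zeros of $f$. So $k(f)+1$ is the number of components of a graph on the odd sites, in which each even site with $f>0$ links all its neighbours. The number of components of a graph is supermodular in its edge set. Hence
$$k(f\vee g)+k(f\wedge g)\ge k(f)+k(g),$$
and the law of $f$ satisfies FKG.

The event $\{f=0\text{ on }\partial\Lambda\}$ is decreasing, and it has positive probability when $Q$ is large. Conditioning on it therefore does not increase $\mathbb Ef_x^2$. The conditional law of $\varphi$ in $\Lambda$ is the uniform zero-boundary law, reweighted by (9). Let $Q\uparrow\mathbb Z^d$, apply Lemma 9, and then let $M\to\infty$.

**Part 2.** Section 6.2 provides a Gibbs measure $\nu$ on homomorphisms that is ergodic under even translations and has finite second moments.

A proper 3-colouring of $\mathbb Z^d$ lifts to a height function, uniquely up to an additive constant. So reduction mod 3 is a bijection between the modifications of $\varphi$ inside a cube and those of its colouring. Hence, for $j=0,1,2$, the law of $c=\varphi+j\bmod3$ is a Gibbs measure for proper colourings.

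Let $\operatorname{av}_R$ denote the average over even sites $y\in[-R,R]^d$. The quantity
$$c_0+\lim_{R\to\infty}\operatorname{av}_R(\varphi_y-\varphi_0)\ \in\ \mathbb R/3\mathbb Z$$
is a function of the colouring alone. By the ergodic theorem it almost surely equals $\nu(\varphi_0)+j$. So the three measures are distinct.

It remains to check that their entropy is maximal. Let $N_\ell$ be the number of proper colourings of $\{0,\dots,\ell\}^d$, so that the maximal entropy is $\lim\ell^{-d}\log N_\ell$. Some colouring of the boundary of this cube has at least $N_\ell\,e^{-O(\ell^{d-1})}$ extensions.

Lift that boundary colouring to heights, and repeat it by reflection in the hyperplanes $x_i\in\ell\mathbb Z$. The cells can then be filled independently. This produces a family of homomorphisms $\psi$ with $|\psi|\le d\ell$.

Now sample $\varphi$ from $\nu$, and let $Q$ be a cube of side $L$. Chebyshev's inequality on a net of spacing $\epsilon L$, together with the Lipschitz property, shows that $\max_{\partial Q}|\varphi|=o(L)$ in probability.

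Let $\varphi^{\min}$ and $\varphi^{\max}$ be the smallest and largest homomorphisms equal to $\varphi$ off $Q$. Then $(\psi\vee\varphi^{\min})\wedge\varphi^{\max}$ equals $\varphi$ off $Q$. It equals $\psi$ at all sites of $Q$ farther than $d\ell+\max_{\partial Q}|\varphi|$ from $\partial Q$.

So, with probability tending to one, the number of extensions of $\varphi|_{Q^c}$ to $Q$ is at least
$$\big(N_\ell\,e^{-O(\ell^{d-1})}\big)^{(1-o(1))(L/\ell)^d}.$$
Given the outside, the colouring of $Q$ is uniform on these extensions. The entropy per site is therefore at least $\ell^{-d}\log N_\ell-O(1/\ell)$. Let $\ell\to\infty$. ∎

## References

* [AGP] A. Adhikari, R. Gheissari, R. Peled, *On the rigidity of sloped height functions in $d\ge3$ and non-crossing surfaces*, arXiv:2609.01499.
* [AK] R. Aharoni, U. Keich, *A generalization of the Ahlswede–Daykin inequality*, Discrete Math. 152 (1996).
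* [AD] M. Aizenman, H. Duminil-Copin, *Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models*, Ann. of Math. 194 (2021).
* [BHM] I. Benjamini, O. Häggström, E. Mossel, *On random graph homomorphisms into $\mathbb Z$*, J. Combin. Theory Ser. B 78 (2000).
* [Bo] T. Bodineau, *Translation invariant Gibbs states for the Ising model*, Probab. Theory Related Fields 135 (2006).
* [BLL] H. Brascamp, E. Lieb, J. Lebowitz, *The statistical mechanics of anharmonic lattices*, Bull. Inst. Internat. Statist. 46 (1975).
* [CL] L. Caffarelli, R. de la Llave, *Planelike minimizers in periodic media*, Comm. Pure Appl. Math. 54 (2001).
* [DMN] N. Datta, A. Messager, B. Nachtergaele, *Rigidity of interfaces in the Falicov–Kimball model*, J. Stat. Phys. 99 (2000).
* [Do] R. Dobrushin, *Gibbs state describing coexistence of phases for a three-dimensional Ising model*, Theory Probab. Appl. 17 (1972).
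* [FSS] J. Fröhlich, B. Simon, T. Spencer, *Infrared bounds, phase transitions and continuous symmetry breaking*, Comm. Math. Phys. 50 (1976).
* [GKRS] D. Galvin, J. Kahn, D. Randall, G. Sorkin, *Phase coexistence and torpid mixing in the 3-coloring model on $\mathbb Z^d$*, SIAM J. Discrete Math. 29 (2015).
* [Ge] H.-O. Georgii, *Gibbs Measures and Phase Transitions*, 2nd ed., de Gruyter, 2011.
* [JL] J. Jiang, S. Lang, *No roughening transition for the Ising model on $\mathbb Z^d$ with $d\ge4$*, arXiv:2611.27805.
* [KR] S. Karlin, Y. Rinott, *Classes of orderings of measures and related correlation inequalities I*, J. Multivariate Anal. 10 (1980).
* [LL] B. Laslier, E. Lubetzky, *GFF for 3D Ising interfaces in three moves of Tetris*, arXiv:2611.16943.
* [MP] A. Magazinov, R. Peled, *Concentration inequalities for log-concave distributions with applications to random surface fluctuations*, Ann. Probab. 50 (2022).
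* [MM] A. Messager, S. Miracle-Solé, *Correlation functions and boundary conditions in the Ising ferromagnet*, J. Stat. Phys. 17 (1977).
* [Pe] R. Peled, *High-dimensional Lipschitz functions are typically flat*, Ann. Probab. 45 (2017).
* [RS] Y. Rinott, M. Saks, *Correlation inequalities and a conjecture for permanents*, Combinatorica 13 (1993).
* [Se] M. Sellke, *Localization of random surfaces with monotone potentials and an FKG-Gaussian correlation inequality*, preprint, 2024.
* [Sh] S. Sheffield, *Random Surfaces*, Astérisque 304 (2005).
* [vB] H. van Beijeren, *Interface sharpness in the Ising system*, Comm. Math. Phys. 40 (1975).
* [Ve] J. Vereecke, *Uncountably many extremal Series–Sinai states for the Ising model on Lobachevsky lattices*, arXiv:2607.08632.
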